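\documentclass[a4paper,12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\ser}[1]{(\!(#1)\!)}
\newcommand{\bK}{\mathbf K}
\newcommand{\bKH}{\mathbf{KH}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\DeclareMathOperator{\const}{const}
\DeclareMathOperator{\lowest}{lowest}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\Aut}{Aut}
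\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\glr}{glr}

\title[Mal'cev--Neumann series rings]{Projective Modules and $K$-Theory of Mal'cev--Neumann Series Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{16E60, 16W60, 19A49, 19D50}
\keywords{Skew Laurent series, Mal'cev--Neumann series, noncommutative Dedekind domains, ideal class groups, assembly maps}

\begin{document}

\begin{abstract}
Let $R=A\ser{\Gamma;\sigma}$ be the Mal'cev--Neumann series ring of an ordered group $\Gamma$ acting arbitrarily on a right noetherian ring $A$; the case $\Gamma=\Z$ is the skew Laurent series ring. If $A$ is a Dedekind domain, commutative or not, then so is $R$. If $A$ is right hereditary, then the monoid of finitely generated projective $R$-modules is the monoid of $\Gamma$-coinvariants of that of $A$. If $A$ is right regular, then $K_0(R)\cong K_0(A)_\Gamma$, and the homotopy coinvariants of the $K$-theory spectrum of $A$ split off the $K$-theory spectrum of $R$. Consequently, the $K$-theoretic assembly map with regular noetherian coefficients is split injective for every bi-orderable group.
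\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a ring, let $\Gamma$ be an ordered group (a group with a total order invariant under left and right multiplication), and let $\sigma\colon\Gamma\to\Aut(A)$, $g\mapsto\sigma_g$, be a homomorphism. The \emph{Mal'cev--Neumann series ring} $R=A\ser{\Gamma;\sigma}$ consists of the series $\sum_{g\in\Gamma}a_gx^g$ with $a_g\in A$ and well-ordered support, multiplied according to $x^gx^h=x^{gh}$ and $x^ga=\sigma_g(a)x^g$. For $\Gamma=\Z$ this is the skew Laurent series ring $A\ser{x;\sigma}$. Mal'cev and Neumann proved that $R$ is a division ring when $A$ is one \cite[Section 14]{Lam}. For the ring theory of $R$ over more general coefficients, see \cite{MS,Tug}.

Our starting point is a theorem of Vitas \cite{Vit}. He proves that if $D$ is a commutative Dedekind domain, then $D\ser{x;\sigma}$ is a noncommutative Dedekind domain in which every right ideal is isomorphic to one extended from $D$. Under the hypothesis that $\sigma$ acts trivially on the ideal class group $G(D)$, he also proves that $K_0(D\ser{x;\sigma})\cong K_0(D)$ and that stably isomorphic finitely generated projective modules are isomorphic.

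The polynomial case suggests what to expect without this hypothesis. For a right noetherian right regular ring $A$, the group $K_0(A[x,x^{-1};\sigma])$ is the cokernel of $1-\sigma$ on $K_0(A)$ \cite[Theorem 12.5.6]{MR}; Smertnig \cite{Sme} used this to construct simple Dedekind domains with prescribed class group. The same formula for $A\ser{x;\sigma}$ can be deduced from Quillen's localization sequence \cite{Qui} for $A[[x;\sigma]]$, and $K_1(A\ser{x;\sigma})$ was described by Pajitnov and Ranicki \cite{PR}. However, the localization argument detects only stable isomorphism classes. It also depends on the power series ring being noetherian, which fails for noncyclic $\Gamma$.

We remove the hypothesis on the action, the commutativity of the coefficients, and the restriction to $\Gamma=\Z$, and we classify projective modules up to isomorphism. Write $V(A)$ for the monoid of isomorphism classes of finitely generated projective right $A$-modules, and $P^g$ for the twist of $P$ by $\sigma_g$. Let $V(A)_\Gamma$ and $K_0(A)_\Gamma$ be the quotients of the monoid $V(A)$ and of the group $K_0(A)$ by the relations $[P^g]=[P]$.

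\begin{mainthm}\label{main1}
Let $A$ be a right noetherian ring with an action $\sigma$ of an ordered group $\Gamma$, and let $R=A\ser{\Gamma;\sigma}$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $A$ is a Dedekind prime ring, then so is $R$. If $A$ is a noncommutative Dedekind domain, then so is $R$.
\item If $A$ is right hereditary, then so is $R$, and extension of scalars gives an isomorphism $V(A)_\Gamma\cong V(R)$.
\item If $A$ is right regular, then so is $R$, and extension of scalars gives an isomorphism $K_0(A)_\Gamma\cong K_0(R)$.
\end{enumerate}
\end{mainthm}

Part (b) fails in global dimension two, and the isomorphism in (c) fails for a singular curve, already for $\Gamma=\Z$ (Examples \ref{ex-plane} and \ref{ex-cusp}). For commutative Dedekind domains the classification is explicit. It shows that the hypothesis in \cite{Vit} is also necessary for cancellation, and for the natural map on $K_0$ to be an isomorphism.

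\begin{mainthm}\label{main2}
Let $D$ be a commutative Dedekind domain and $R=D\ser{\Gamma;\sigma}$. Every nonzero finitely generated projective $R$-module is isomorphic to $\fa R\oplus R^n$ for a nonzero ideal $\fa\lhd D$ and a unique $n\geq0$. For nonzero ideals $\fa,\fb\lhd D$ the following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\fa R\simeq\fb R$ if and only if $[\fa]$ and $[\fb]$ lie in the same $\Gamma$-orbit in $G(D)$.
\item For $n\geq1$, we have $\fa R\oplus R^n\simeq\fb R\oplus R^n$ if and only if $[\fa]$ and $[\fb]$ have the same image in $G(D)_\Gamma$.
\end{enumerate}
In particular, $G(R)\cong G(D)_\Gamma$. Each of the following is equivalent to $\Gamma$ acting trivially on $G(D)$: the map $K_0(D)\to K_0(R)$ is injective; the monoid $V(R)$ is cancellative; all finitely generated stably free $R$-modules are free. The general linear rank $\glr(R)$ is $1$ in this case and $2$ otherwise.
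\end{mainthm}

Finally, we consider the higher $K$-groups. Let $\bK$ denote the connective algebraic $K$-theory spectrum, let $\bK(A)_{h\Gamma}$ denote the homotopy coinvariants, and let $A*\Gamma\subseteq R$ be the skew group ring.

\begin{mainthm}\label{main3}
Let $A$ be a right noetherian right regular ring with an action $\sigma$ of an ordered group $\Gamma$, and let $R=A\ser{\Gamma;\sigma}$. Then the composite
$$\bK(A)_{h\Gamma}\longrightarrow\bK(A*\Gamma)\longrightarrow\bK(R),$$
whose first arrow is the assembly map, has a left homotopy inverse. In particular, for the trivial action, the assembly map
$$H_n(B\Gamma;\bK(A))\longrightarrow K_n(A[\Gamma])$$
is split injective for every $n$.
\end{mainthm}

The composite is not an equivalence in general: for a field $k$, the group $K_1(k\ser{x})$ has the additional factor $1+xk[[x]]$. The last assertion of Theorem \ref{main3} is the integral $K$-theoretic Novikov conjecture, with regular noetherian coefficients, for bi-orderable groups. Earlier results give rational injectivity for $A=\Z$ and groups with finitely generated homology \cite{BHM}, and integral injectivity for groups with a finite classifying space and finite asymptotic dimension \cite{Bar,CG} or finite decomposition complexity \cite{RTY}. Theorem \ref{main3} needs no finiteness assumption on $\Gamma$. It applies, for instance, to Thompson's group $F$ and to all residually torsion-free nilpotent groups. We are not aware of an earlier proof for bi-orderable groups.

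Our main tool is a finite generating set of a submodule that is a standard basis for all orderings of the monomials at once. We obtain it by the compactness argument of Schwartz \cite{Sch} and Sikora \cite{Sik} for universal Gr\"obner bases, which is applied to commutative power series in \cite{PS}. Section \ref{sec-ext} generalizes the extension proposition \cite[Proposition 3.1]{Vit}. In Section \ref{sec-proj} we move through the orderings one step at a time, as in the Gr\"obner walk \cite{CKM}.

\section{Preliminaries}\label{sec-prelim}

Throughout, $A$ is right noetherian, $R=A\ser{\Gamma;\sigma}$, the identity of $\Gamma$ is $e$, and modules are right modules. A right noetherian ring is \emph{right regular} if each finitely generated module has finite projective dimension.

We use two facts due to Neumann \cite[Section 14]{Lam}. If $Y,Y'\subseteq\Gamma$ are well ordered, then so is $YY'$, and each of its elements has only finitely many factorizations $yy'$. If $Y\subseteq\{g\mid g>e\}$ is well ordered, then so is $\bigcup_kY^k$, and each of its elements lies in only finitely many $Y^k$. By the second fact, if the entries of a square matrix $X$ over $R$ are supported in $\{g\mid g>e\}$, then $\sum_{k\geq0}X^k$ is well defined and inverse to $1-X$.

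For an $A$-module $M$, let $M\ser{\Gamma}$ be the set of series $f=\sum_gf_gx^g$ with $f_g\in M$ and well-ordered support. It is an $R$-module via $(mx^g)(ax^h)=m\sigma_g(a)x^{gh}$. For $f\neq0$, let $v(f)$ be the least element of the support and put $\lowest(f)=f_{v(f)}$. Put $v(0)=\infty$. Then $v(fr)\geq v(f)v(r)$ for $r\in R$.

The functor $M\mapsto M\ser{\Gamma}$ is exact, as one checks coefficientwise. Using a finite presentation, we get
$$M\otimes_AR\simeq M\ser{\Gamma}$$
for finitely generated $M$. If $m_1,\dots,m_k$ generate $M$, then every $f\in M\ser{\Gamma}$ can be written as $\sum_jm_jr_j$ with $v(r_j)\geq v(f)$.

The \emph{twist} $M^g$ is the $A$-submodule $Mx^g$ of $M\ser{\Gamma}$. Thus $M^g\simeq M\otimes_AAx^g$, and since $Ax^g\otimes_AR\simeq R$ as $(A,R)$-bimodules, we have $M^g\otimes_AR\simeq M\otimes_AR$. Extension of scalars therefore induces homomorphisms
\begin{equation}\label{maps}
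V(A)_\Gamma\to V(R)\qquad\text{and}\qquad K_0(A)_\Gamma\to K_0(R).
\end{equation}

A \emph{Dedekind prime ring} is a prime ring, noetherian and hereditary on both sides, that has no nonzero proper idempotent ideals. The last condition may be replaced by invertibility of all nonzero ideals. Every nonzero right ideal of such a ring is a generator; see \cite[Sections 5.2 and 5.6]{MR} for these facts. A \emph{noncommutative Dedekind domain} is a Dedekind prime ring without zero divisors, commutative rings being allowed. Its \emph{ideal class group}, written $G(\,\cdot\,)$, is the kernel of the rank map $K_0\to\Z$.

\section{Standard bases}\label{sec-bases}

Let $M=M_1\oplus\dots\oplus M_n$ be a finitely generated $A$-module with a fixed decomposition. We call the elements of $\Omega=\{1,\dots,n\}\times\Gamma$ \emph{positions}, and let $\Gamma$ act on them by $(i,g)h=(i,gh)$. The \emph{coefficient} of $f=(f^{(1)},\dots,f^{(n)})\in M\ser{\Gamma}$ at $(i,g)$ is $f^{(i)}_g\in M_i$. A total order $\prec$ on $\Omega$ is \emph{admissible} if it is $\Gamma$-invariant and $(i,g)\prec(i,h)$ whenever $g<h$.

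Fix an admissible order. The positions at which $f$ has a nonzero coefficient form a finite union of well-ordered sets, hence a well-ordered set. For $f\neq0$, let $\pos(f)$ be the least of them, and let $\lowest_\prec(f)$ be the coefficient there. For nonzero $r\in R$, the series $fr$ vanishes at all positions before $\pos(f)v(r)$, and its coefficient at that position lies in $\lowest_\prec(f)A$.

Given a submodule $C\leq M$, we call $f$ \emph{$C$-reduced} if at no position it has a nonzero coefficient lying in $C$.

\begin{lemma}\label{division}
Let $B$ be a finite set of nonzero elements of $M\ser{\Gamma}$, and let $C\leq M$ be generated by the $\lowest_\prec(b)$ with $b\in B$. Every nonzero $f\in M\ser{\Gamma}$ can be written as
$$f=\sum_{b\in B}br_b+f',$$
where $f'$ is $C$-reduced, $r_b\in R$, and $\pos(b)v(r_b)\succeq\pos(f)$ whenever $r_b\neq0$. If $f'=0$, then $\lowest_\prec(f)\in C$.
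\end{lemma}

\begin{proof}
By transfinite recursion we construct strictly increasing positions $\omega_\alpha$ and monomials $t_{b,\alpha}\in R$, each of which is zero or satisfies $\pos(b)v(t_{b,\alpha})=\omega_\alpha$. Suppose that this is done for all $\beta<\alpha$. For fixed $b$, the exponents of the nonzero $t_{b,\beta}$ increase strictly with $\beta$, so $r_{b,\alpha}=\sum_{\beta<\alpha}t_{b,\beta}$ belongs to $R$. Put
$$y_\alpha=f-\sum_{b\in B}br_{b,\alpha}.$$
If $y_\alpha$ is $C$-reduced, we stop. Otherwise let $\omega_\alpha=(i,g)$ be the least position at which $y_\alpha$ has a nonzero coefficient $c\in C$. Write $c=\sum\lowest_\prec(b)a_b$ with $a_b\in A$, where the sum runs over those $b$ for which $\pos(b)$ has the form $(i,g_b)$. For these $b$ put $t_{b,\alpha}=x^{g_b^{-1}}a_bx^g$, and for the others put $t_{b,\alpha}=0$. Then $y_{\alpha+1}$ has no nonzero coefficient in $C$ at any position $\preceq\omega_\alpha$. For $\beta<\alpha$, the series $y_\alpha$ and $y_{\beta+1}$ agree at all positions $\preceq\omega_\beta$, so indeed $\omega_\alpha\succ\omega_\beta$.

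Since $\Omega$ is a set, the recursion stops at some $\alpha$, and we take $r_b=r_{b,\alpha}$ and $f'=y_\alpha$. The inequalities hold because every $\omega_\beta$ is at least $\pos(f)$. They imply that the coefficient of each $br_b$ at $\pos(f)$ lies in $C$, which gives the last assertion.
\end{proof}

Let $N\leq M\ser{\Gamma}$ be an $R$-submodule. Let $C_i$ be the set of coefficients at $(i,e)$ of those $f\in N$ that vanish at all positions before $(i,e)$. This is an $A$-submodule of $M_i$, and we put
$$\const_\prec(N)=C_1\oplus\dots\oplus C_n.$$
Right multiplication by $x^g$ shifts positions and preserves coefficients. Hence the nonzero elements of $C_i$ are exactly the $\lowest_\prec(f)$ with $0\neq f\in N$ and $\pos(f)\in\{i\}\times\Gamma$.

A \emph{standard basis} of $N$ for $\prec$ is a finite set $B\subseteq N\setminus\{0\}$ whose lowest coefficients generate $\const_\prec(N)$. One exists because $M$ is noetherian.

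\begin{corollary}\label{generation}
Let $B$ be a standard basis of $N$ for $\prec$. Every nonzero $f\in N$ can be written as $\sum_{b\in B}br_b$ with $\pos(b)v(r_b)\succeq\pos(f)$ whenever $r_b\neq0$.
\end{corollary}

\begin{proof}
The remainder $f'$ in Lemma \ref{division} lies in $N$ and is $\const_\prec(N)$-reduced. It can have no lowest coefficient, so it is zero.
\end{proof}

In particular, we recover the known fact that $R$ is right noetherian.

\begin{proposition}\label{universal}
Every submodule $N\leq M\ser{\Gamma}$ has a \emph{universal standard basis}, that is, a finite subset that is a standard basis for every admissible order.
\end{proposition}

\begin{proof}
The admissible orders form a closed, hence compact, subset of $\{0,1\}^{\Omega\times\Omega}$. Given an admissible order $\prec$, choose a standard basis $B$ for it and put $C=\const_\prec(N)$. Let $U$ be the set of admissible orders that give each $b\in B$ the same lowest position as $\prec$ does. This condition involves only comparisons between the finitely many positions $(i,v(b^{(i)}))$ with $b^{(i)}\neq0$, so $U$ is an open neighborhood of $\prec$.

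Let ${\prec'}\in U$ and $0\neq f\in N$. The lowest coefficients of the elements of $B$ for $\prec'$ still generate $C$. Apply Lemma \ref{division} with the order $\prec'$. The remainder is a $C$-reduced element of $N$. Being $C$-reduced does not depend on the order, and $C=\const_\prec(N)$, so the remainder is zero. Hence $\lowest_{\prec'}(f)\in C$, and $B$ is a standard basis for $\prec'$.

Finitely many of the sets $U$ cover the space of admissible orders. The union of the corresponding sets $B$ is a universal standard basis.
\end{proof}

We will use orders defined by weights. Given $u\in\Gamma^n$, compare the positions $(i,g)$ by the value of $u_ig$, and break ties by a fixed total order on the indices $i$. This order is admissible. Put
$$v_u(f)=\min_iu_iv(f^{(i)}).$$
By Corollary \ref{generation}, if $B$ is a universal standard basis of $N$, then for every $u\in\Gamma^n$ and every $f\in N$ there is an expression
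\begin{equation}\label{weighted}
f=\sum_{b\in B}br_b\qquad\text{with}\qquad v_u(b)v(r_b)\geq v_u(f)\quad\text{for all }b\in B.
\end{equation}

\section{Extension proposition and the Dedekind property}\label{sec-ext}

In this section $n=1$, so there is only one admissible order, and
$$\const(N)=\{\,f_e\mid f\in N,\ v(f)\geq e\,\}.$$

\begin{proposition}\label{extension}
Let $M$ be a finitely generated $A$-module and $N\leq M\ser{\Gamma}$ a submodule. Let $\pi\colon P\to\const(N)$ be a surjection with $P$ finitely generated projective. Then there is a surjection of $R$-modules $\theta\colon P\ser{\Gamma}\to N$ with
$$\const(\ker\theta)=\ker\pi.$$
In particular, if $\const(N)$ is projective, then $N\simeq\const(N)\otimes_AR$.
\end{proposition}

\begin{proof}
The map $f\mapsto f_e$ from $\{f\in N\mid v(f)\geq e\}$ onto $\const(N)$ is $A$-linear. Lift $\pi$ through it, and extend the lift to an $R$-linear map $\theta\colon P\ser{\Gamma}=P\otimes_AR\to N$. Let $p_1,\dots,p_k$ generate $P$. If $f\in P\ser{\Gamma}$ and $v(f)\geq e$, then $f=\sum_jp_jr_j$ with $v(r_j)\geq e$, and therefore $\theta(f)_e=\pi(f_e)$. This proves that $\const(\ker\theta)\subseteq\ker\pi$.

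The elements $\theta(p_j)$ with $\pi(p_j)\neq0$ form a standard basis of $N$ and satisfy $v(\theta(p_j))=e$. By Corollary \ref{generation}, every $y\in N$ equals $\theta(f)$ for some $f$ with $v(f)\geq v(y)$. In particular, $\theta$ is surjective. If $p\in\ker\pi$, then $v(\theta(p))>e$, so $\theta(p)=\theta(f)$ with $v(f)>e$. Now $p-f\in\ker\theta$ shows that $p\in\const(\ker\theta)$.

For the last assertion, take $\pi$ to be the identity.
\end{proof}

Induction on the projective dimension of $\const(N)$ gives the following.

\begin{corollary}\label{resolution}
If $\const(N)$ has projective dimension at most $d$, then $N$ has a resolution of length at most $d$ by modules $P\otimes_AR$ with $P$ finitely generated projective.
\end{corollary}

\begin{theorem}\label{dedekind}
If $A$ is right hereditary, then so is $R$, and $V(A)\to V(R)$ is surjective. If $A$ is right regular, then so is $R$, and $K_0(A)\to K_0(R)$ is surjective. If $A$ is a Dedekind prime ring or a noncommutative Dedekind domain, then so is $R$.
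\end{theorem}

\begin{proof}
The first two assertions follow by applying Corollary \ref{resolution} to submodules of $R^m=A^m\ser{\Gamma}$.

Let $A$ be a Dedekind prime ring. Writing series as $\sum x^ga_g$ shows that $R^{\mathrm{op}}$ is a Mal'cev--Neumann series ring of $\Gamma^{\mathrm{op}}$ over $A^{\mathrm{op}}$. Hence $R$ is noetherian and hereditary on both sides. Any two nonzero ideals of $R$ contain elements $f$ and $f'$, respectively, with $v(f)=v(f')=e$. Choosing $a\in A$ with $f_eaf'_e\neq0$, we get $faf'\neq0$. Thus $R$ is prime. Lowest coefficients likewise show that $R$ is a domain if $A$ is.

Let $I=I^2$ be a nonzero ideal of $R$. The right ideal $\const(I)$ is a projective generator over $A$, so $I\simeq\const(I)\otimes_AR$ is a generator over $R$. Hence the images of the homomorphisms $\varphi\colon I_R\to R_R$ sum to $R$. But $\varphi(I)=\varphi(I)I\subseteq I$ for each of them, so $I=R$.
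\end{proof}

\section{Classifying the projective modules}\label{sec-proj}

To finish the proof of Theorem \ref{main1}, we need the injectivity of the maps \eqref{maps}. The next proposition breaks an isomorphism over $R$ into finitely many steps over $A$.

\begin{proposition}\label{walk}
Let $P$ and $Q$ be finitely generated $A$-modules with $P\ser{\Gamma}\simeq Q\ser{\Gamma}$. Then there are submodules
$$0=P_0\subseteq\dots\subseteq P_m=P,\qquad Q=Q_0\supseteq\dots\supseteq Q_m=0,$$
elements $h_1,\dots,h_m\in\Gamma$, and, for $1\leq i\leq m$, exact sequences of $A$-modules
\begin{equation}\label{two-sequences}
0\to Q_i^{h_i}\to L_i\to P_i\to0,\qquad 0\to P_{i-1}\to L_i\to Q_{i-1}^{h_i}\to0.
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $P\neq0$. Let $N\leq(P\oplus Q)\ser{\Gamma}$ be the graph of an isomorphism. Both components of a nonzero element $(p,q)\in N$ are nonzero, and we call $v(p)v(q)^{-1}$ its \emph{slope}. The slope is unchanged by right multiplication by $x^h$. For $g\in\Gamma$, let $P_{\leq g}$ consist of $0$ and the elements $\lowest(p)$, where $(p,q)\in N$ has slope at most $g$. Define $P_{<g}$ in the same way, and define $Q_{\geq g}$ and $Q_{>g}$ using $\lowest(q)$.

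The weight $(e,g)$ gives two admissible orders, according to how ties are broken. For these two orders, $\const_\prec(N)$ equals
$$P_{\leq g}\oplus Q_{>g}\qquad\text{and}\qquad P_{<g}\oplus Q_{\geq g}.$$
Let $B$ be a universal standard basis of $N$. Each of the four sets is then a submodule, generated by the lowest coefficients coming from the elements of $B$ with slope in the indicated range. If $g_1<\dots<g_m$ are the slopes occurring in $B$, it follows that
$$P_{<g_1}=0,\qquad P_{\leq g_i}=P_{<g_{i+1}},\qquad Q_{>g_i}=Q_{\geq g_{i+1}},\qquad Q_{>g_m}=0.$$
By the first and last equalities, all slopes in $N$ lie between $g_1$ and $g_m$. Since $N$ projects onto both summands, we get $P_{\leq g_m}=P$ and $Q_{\geq g_1}=Q$. Put $P_i=P_{\leq g_i}$, $Q_i=Q_{>g_i}$, and $h_i=g_i^{-1}$ for $1\leq i\leq m$.

Let $L_i$ be the image of the $A$-linear map
$$\{\,(p,q)\in N\mid v(p)\geq e,\ v(q)\geq h_i\,\}\to P\oplus Q^{h_i},\qquad(p,q)\mapsto(p_e,\,q_{h_i}x^{h_i}).$$
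An element of $N$ with $v(p)=e$ lies in the domain exactly when its slope is at most $g_i$. An element with $v(q)=h_i$ has $v(p)>e$ exactly when its slope exceeds $g_i$. So the projection $L_i\to P$ has image $P_{\leq g_i}$ and kernel $(Q_{>g_i})^{h_i}$. In the same way, the projection $L_i\to Q^{h_i}$ has image $(Q_{\geq g_i})^{h_i}$ and kernel $P_{<g_i}$. These are the sequences \eqref{two-sequences}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
By Theorem \ref{dedekind}, only injectivity remains. Let $P$ and $Q$ be finitely generated projective $A$-modules.

Suppose that $A$ is right hereditary and $P\otimes_AR\simeq Q\otimes_AR$. All $P_i$ and $Q_i$ in Proposition \ref{walk} are projective, so the sequences \eqref{two-sequences} split and
$$P_i\oplus Q_i^{h_i}\simeq P_{i-1}\oplus Q_{i-1}^{h_i}.$$
Thus $[P_i]+[Q_i]\in V(A)_\Gamma$ does not depend on $i$. Comparing $i=0$ and $i=m$ gives $[Q]=[P]$.

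Suppose that $A$ is right regular and that $[P]-[Q]$ maps to zero in $K_0(R)$. After adding the same free module to $P$ and $Q$, we may assume that $P\otimes_AR\simeq Q\otimes_AR$. By regularity, $K_0(A)$ is the Grothendieck group of all finitely generated $A$-modules, compatibly with twisting. By \eqref{two-sequences}, the class $[P_i]+[Q_i]\in K_0(A)_\Gamma$ does not depend on $i$, and again $[Q]=[P]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
By Theorem \ref{main1}(b), the monoid $V(R)$ is the quotient of $V(D)$ by the equivalence relation generated by the moves
$$P\oplus Q\longmapsto P^g\oplus Q.$$
By Steinitz's theorem, a nonzero element of $V(D)$ is determined by its rank and its determinant in $G(D)$, and all determinants occur in each positive rank. We have $\fa\otimes_DR\simeq\fa R$ and $\fa^g\simeq\sigma_g^{-1}(\fa)$. Hence a move preserves the rank and adds $g^{-1}c-c$ to the determinant, where $c=\det P$ and $G(D)$ is written additively.

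In rank one, $P$ or $Q$ is zero, so the equivalence classes are the orbits. In rank at least two, every module has a rank one summand $P$ of any prescribed class $c$. The equivalence classes are then the cosets of the subgroup generated by all $g^{-1}c-c$. This proves the classification, and with it $G(R)\cong G(D)_\Gamma$.

If the action on $G(D)$ is trivial, then $V(R)\cong V(D)$, and the three listed properties hold. Otherwise, choose $\fa$ with $[\fa]=gc-c\neq0$. Then $\fa R$ is stably free by (b) and not free by (a), so all three properties fail. Finally, $\glr(R)$ is the least $t\geq1$ such that all finitely generated stably free modules of rank at least $t$ are free \cite[Section 11.1]{MR}, and those of rank at least two are free by (b).
\end{proof}

\begin{example}
Let $D$ be the ring of integers of $\mathbb Q(\sqrt{-23})$ and let $\sigma$ be complex conjugation, which acts on $G(D)\cong\Z/3\Z$ as $-1$. For $R=D\ser{x;\sigma}$ we get $K_0(R)\cong\Z\not\cong K_0(D)$. The ring $R$ has exactly two isomorphism classes of nonzero right ideals.
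\end{example}

The next two examples concern the hypotheses in Theorem \ref{main1}(b) and (c). The first follows Stafford's method of constructing stably free right ideals \cite{Sta}.

\begin{example}\label{ex-plane}
Let $A=k[y,z]$ for a field $k$, let $\sigma$ be the $k$-automorphism with $\sigma(y)=y+1$ and $\sigma(z)=z$, and let $R=A\ser{x;\sigma}$. Since $(z+x)y-y(z+x)=x$ is a unit, we have $yR+(z+x)R=R$. Hence
$$I=\{\,f\in R\mid(z+x)f\in yR\,\}$$
satisfies $I\oplus R\simeq R^2$. A series $\sum f_ix^i$ lies in $I$ if and only if
$$zf_i(0,z)+f_{i-1}(1,z)=0\qquad\text{for all }i.$$
So its lowest coefficient lies in $yA\cap\bigl((y-1)A+zA\bigr)=y(y-1)A+yzA$. Since $y(y-1)$ and $yz+(y-1)x$ belong to $I$, this ideal equals $\const(I)$. It is not principal, whereas $\const(fR)=\lowest(f)A$ for $f\neq0$. Thus $I$, which has rank one, is not free. All finitely generated projective $A$-modules are free by Seshadri's theorem, so $V(A)\to V(R)$ is not surjective.
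\end{example}

\begin{example}\label{ex-cusp}
Let $A=k[t^2,t^3]$, $R=A\ser{x}$, and $R'=k[t]\ser{x}$, with trivial action. The common ideal $t^2R'$ of $R$ and $R'$ has the quotients $k\ser{x}$ and $k\ser{x}[t]/(t^2)$. The units of $R'$ are the series $\lambda x^j(1+xh)$ with $\lambda\in k^\times$, $j\in\Z$, and $h\in k[t][[x]]$. The Units--Pic sequence \cite[Section I.3]{Wei} therefore gives an embedding $k\ser{x}/xk[[x]]\to\Pic(R)$, which sends $c$ to the line bundle patched by $1+ct$. The same sequence for $A\subseteq k[t]$ shows that the image of $\Pic(A)$ consists of the classes of the constants $c\in k$. The class of $x^{-1}$ is not among them. Taking determinants, we see that $K_0(A)\to K_0(R)$ is not surjective.
\end{example}

\section{Splitting the assembly map}

In this section $A$ is right regular. We resolve $\bK(R)$ by the $K$-theory of free modules equipped with several weighted valuations, and then pass to lowest terms.

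A \emph{module} over a small preadditive category $\cC$ is a contravariant additive functor from $\cC$ to abelian groups. It is \emph{free} if it is a direct sum of representable functors. We write $\bK(\cC)$ for the connective $K$-theory spectrum of the finitely generated projective $\cC$-modules.

For a finite set $S$, let $\cC_S$ be the preadditive category with object set $\Gamma^S$ and morphisms
$$\cC_S(w,w')=\{\,r\in R\mid w'_sv(r)\geq w_s\text{ for all }s\in S\,\},$$
composed by multiplication in $R$. Thus $\cC_\emptyset$ is the ring $R$. For $S\neq\emptyset$, the condition on $r$ reads
$$v(r)\geq d(w,w'),\qquad\text{where}\quad d(w,w')=\max_{s\in S}\,(w'_s)^{-1}w_s.$$
The group $\Gamma$ acts on $\Gamma^S$ by right multiplication, and $x^g\colon wg\to w$ is an isomorphism. A map $T\to S$ induces a functor $\cC_S\to\cC_T$, given by precomposition on objects and by inclusion on morphisms. Taking $S=[p]=\{0,\dots,p\}$, we get a simplicial spectrum $\bK(\cC_{[\bullet]})$ with an augmentation to $\bK(R)$.

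\begin{proposition}\label{descent}
The augmentation $|\bK(\cC_{[\bullet]})|\to\bK(R)$ is an equivalence, where the bars denote the homotopy colimit.
\end{proposition}

The proof needs three lemmas. Let $F=\bigoplus_{i=1}^n\cC_S(-,w^i)$ be a finitely generated free module. For $s\in S$ and $f\in R^n$ put $v_s(f)=\min_iw^i_sv(f^{(i)})$. Then
$$F(w)=\{\,f\in R^n\mid v_s(f)\geq w_s\text{ for all }s\in S\,\},$$
and morphisms act by right multiplication. An $R$-submodule $N\leq R^n$ defines the submodule $F\cap N\colon w\mapsto F(w)\cap N$. A homomorphism between finitely generated free modules is left multiplication by a matrix over $R$, so its kernel has this form.

\begin{lemma}\label{coherent}
The module $F\cap N$ is finitely generated.
\end{lemma}

\begin{proof}
For $S=\emptyset$ this holds because $R$ is right noetherian, so let $S\neq\emptyset$. Let $B$ be a universal standard basis of $N\leq(A\oplus\dots\oplus A)\ser{\Gamma}$. Each $b\in B$ lies in $F(w^b)$, where $w^b=(v_s(b))_{s\in S}$. We claim that these elements generate $F\cap N$.

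Fix $w$ and put $u_i=d(w,w^i)^{-1}$, so that $F(w)=\{f\mid v_u(f)\geq e\}$. By \eqref{weighted}, each $f\in F(w)\cap N$ can be written as $\sum br_b$ with $v_u(b)v(r_b)\geq e$. For $r_b\neq0$ this inequality says that $bx^{v(r_b)}\in F(w)$, that is, $v_s(b)v(r_b)\geq w_s$ for all $s$. Hence $r_b\in\cC_S(w,w^b)$, as required.
\end{proof}

It follows that the finitely presented $\cC_S$-modules form an abelian category $\cM_S$, which is closed under finitely generated submodules.

\begin{lemma}\label{regular}
Every object of $\cM_S$ has a finite resolution by finitely generated projective modules.
\end{lemma}

\begin{proof}
For $S=\emptyset$ this is part of Theorem \ref{dedekind}. Otherwise fix $s\in S$ and put $T=S\setminus\{s\}$. We may replace $\cC_S$ by the equivalent full subcategory $\cC$ on the objects with $w_s=e$, and we identify these objects with the elements of $\Gamma^T$. All morphisms of $\cC$ have $v\geq e$, and those with $v>e$ form an ideal $\cJ$. The quotient $\cA=\cC/\cJ$ is the incidence category of the product order on $\Gamma^T$: we have $\cA(u,u')=A$ if $u\leq u'$, and $\cA(u,u')=0$ otherwise.

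We first show that a finitely presented $\cA$-module has finite projective dimension. Its presentation involves only objects in $Y^T$ for some finite set $Y\subseteq\Gamma$. Modules over the full subcategory on $Y^T$ are modules over an iterated triangular matrix ring over $A$, and this ring is right noetherian and right regular. Extend such a module $E$ to $\cA$ by $u\mapsto E(\lceil u\rceil)$, where $\lceil u\rceil$ is the least element of $Y^T$ that is at least $u$, and by $u\mapsto0$ if there is none. This extension is exact and preserves representable modules. So the given module is the extension of a finitely generated $E$, and a finite projective resolution of $E$ extends to one of it.

For a $\cC$-module $H$ write $\overline H=H/H\cJ$. Let $H=F\cap N$, with $F$ a finitely generated free $\cC$-module. If $f\in H(u)$ is nonzero, then $g=v(f)\geq e$, and
\begin{equation}\label{factor}
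f=f'x^g\quad\text{with}\quad f'\in H(ug^{-1}),\quad v(f')=e,\quad x^g\in\cC(u,ug^{-1}).
\end{equation}
Here $ug^{-1}$ is formed in $\Gamma^T$. It follows that $H\cJ$ consists exactly of the elements of $H$ with $v>e$. In particular, $\overline H\to\overline F$ is injective.

Now resolve an object of $\cM_S$ by finitely generated free modules $F_k$, and let $H_k=\ker(F_k\to F_{k-1})$ for $k\geq1$. By the previous paragraph, the sequences
\begin{equation}\label{syzygy}
0\to H_{k+1}\to F_{k+1}\to H_k\to0
\end{equation}
remain exact modulo $\cJ$. The $\cA$-module $\overline H_1$ is finitely presented, so $\overline H_k$ is projective for some $k$. For this $k$, put $H=H_{k+1}$ and lift a retraction $\overline F_{k+1}\to\overline H$ to a map $F_{k+1}\to H$. Its restriction $\rho\colon H\to H$ induces the identity on $\overline H$.

The map $\rho$ is injective: in \eqref{factor} we have $f'\notin H\cJ$, so $\rho(f')\neq0$ and $\rho(f)=\rho(f')x^g\neq0$. Its cokernel $Z$ is finitely generated and satisfies $Z=Z\cJ$. Choose a surjection $\varepsilon\colon F\to Z$ with $F$ finitely generated free. Then $\varepsilon=\varepsilon X$ for an endomorphism $X$ of $F$ with entries in $\cJ$. The inverse $\sum_jX^j$ of $1-X$ is again an endomorphism of $F$, because the morphism groups of $\cC$ are defined by lower bounds on supports. Hence $\varepsilon=0$, and $\rho$ is bijective. Therefore \eqref{syzygy} splits and $H_k$ is projective.
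\end{proof}

By Quillen's resolution theorem \cite[Section 4]{Qui}, we now have $\bK(\cC_S)\simeq\bK(\cM_S)$, where the right side is the $K$-theory of an abelian category.

For $s\in S$ and $T=S\setminus\{s\}$, let $L_s$ denote extension of scalars along $\cC_S\to\cC_T$. Write the objects of $\cC_S$ as pairs $(u,g)\in\Gamma^T\times\Gamma$. For $g\leq g'$, the morphism $1\colon(u,g)\to(u,g')$ gives a \emph{transition map} $H(u,g')\to H(u,g)$, and
\begin{equation}\label{colimit}
(L_sH)(u)=\varinjlim_gH(u,g),
\end{equation}
where $g$ decreases in $\Gamma$. Indeed, the natural map from right to left is an isomorphism for representable $H$, and both sides preserve colimits. In particular, $L_s$ is exact. If a submodule $H'\subseteq H$ is generated by certain elements, then $L_sH'\subseteq L_sH$ is generated by their images. For distinct indices, the functors $L_s$ commute up to canonical isomorphism.

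For $I\subseteq S$, let $\cM_S^I$ be the Serre subcategory of $\cM_S$ formed by the modules $H$ with $L_iH=0$ for all $i\in I$.

\begin{lemma}\label{quotient}
Let $s\in S\setminus I$ and $T=S\setminus\{s\}$. Then $L_s$ induces an equivalence
$$\cM_S^I/\cM_S^{I\cup\{s\}}\to\cM_T^I.$$
\end{lemma}

\begin{proof}
The induced functor is exact and kills no nonzero object, so it is faithful.

Let $H,H'\in\cM_S^I$ and let $\varphi\colon L_sH\to L_sH'$ be a homomorphism. By \eqref{colimit}, we can lift finitely many generators of the graph of $\varphi$ to $H\oplus H'$. They generate a submodule $H''\in\cM_S^I$ such that $L_sH''$ is this graph. The kernel and cokernel of the projection $H''\to H$ are killed by $L_s$. So $H\leftarrow H''\to H'$ is a morphism in the quotient category, and it maps to $\varphi$. Thus the functor is full.

Finally, let $E\in\cM_T^I$. A presentation matrix of $E$ lifts to $\cC_S$: give the generators arbitrary $s$-coordinates, and give the relations sufficiently small ones. Hence $E\simeq L_sH$ for some $H\in\cM_S$, with generators $h_1,\dots,h_m$, say. For $i\in I$ we have $L_sL_iH\simeq L_iE=0$. By \eqref{colimit}, some transition map in the coordinate $s$ takes $h_j$ to an element $h'_j$ whose image in $L_iH$ vanishes for all $i\in I$. The submodule $H'$ generated by the $h'_j$ lies in $\cM_S^I$, and $L_sH'=L_sH\simeq E$.
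\end{proof}

\begin{proof}[Proof of Proposition \ref{descent}]
By Lemma \ref{quotient} and Quillen's localization theorem \cite[Section 5]{Qui}, there are natural fiber sequences
$$\bK(\cM_S^{I\cup\{s\}})\to\bK(\cM_S^I)\to\bK(\cM_{S\setminus\{s\}}^I).$$
They are fiber sequences of spectra because the second map is surjective on $K_0$. Fix $n$. For $I\subseteq[n]$, consider the cube $S\mapsto\bK(\cM_S^I)$ indexed by $I\subseteq S\subseteq[n]$. Taking fibers in a direction $s\notin I$ gives the cube belonging to $I\cup\{s\}$. Starting from $I=\emptyset$, we find that the $(n+1)$-cube $S\mapsto\bK(\cC_S)$ has total fiber $\bK(\cM_{[n]}^{[n]})$. Its total cofiber is therefore
$$\Sigma^{n+1}\bK(\cM_{[n]}^{[n]}),$$
which has no homotopy in degrees at most $n$.

The homotopy colimit of a simplicial spectrum over $\Delta_{\leq n}^{\mathrm{op}}$ can be computed over the poset of nonempty subsets of $[n]$ \cite[Lemma 1.2.4.17]{Lur}. Hence the total cofiber above is the cofiber of the map from the $n$th partial realization of $\bK(\cC_{[\bullet]})$ to $\bK(R)$. Passing to the colimit over $n$, we see that the augmentation has contractible cofiber.
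\end{proof}

We next recall the assembly map, in the form given in \cite{DL,BR}. For a right $\Gamma$-set $X$, let $\cB(X)$ be the preadditive category with object set $X$ and
$$\cB(X)(w,w')=\bigoplus_{g\in\Gamma,\ w'g=w}Ax^g.$$
The functor $X\mapsto\bK(\cB(X))$ takes disjoint unions to sums. It takes $\Gamma$ to $\bK(A)$, with the action by twisting, and a point to $\bK(A*\Gamma)$. Put $\cB_S=\cB(\Gamma^S)$. Since $[p]\mapsto\Gamma^{[p]}$ is the standard simplicial model of $E\Gamma$, we have
$$|\bK(\cB_{[\bullet]})|\simeq\bK(A)_{h\Gamma},$$
and the augmentation to $\bK(\cB_\emptyset)=\bK(A*\Gamma)$ is the assembly map. Note that $\cB_S$ is a subcategory of $\cC_S$, naturally in $S$.

For $S\neq\emptyset$, the morphisms $r\colon w\to w'$ with $w'_sv(r)>w_s$ for \emph{all} $s\in S$ form an ideal of $\cC_S$. Let $\cD_S$ be the quotient, so that $\cD_S(w,w')=Ax^{d(w,w')}$. The functors $\cC_S\to\cC_T$ respect these ideals, so $\cD_S$ is functorial in the nonempty set $S$.

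We use Weibel's homotopy $K$-theory $\bKH$ \cite[Section IV.12]{Wei}, which is defined for preadditive categories by the same formula as for rings. It receives a natural map from $\bK$, and this map is an equivalence for right noetherian right regular rings. Moreover, $\bKH$ is Morita invariant, commutes with filtered colimits and finite products, and is unchanged when a nilpotent ideal is factored out.

\begin{lemma}\label{nil}
For $S\neq\emptyset$, the map $\bK(\cB_S)\to\bKH(\cD_S)$ is an equivalence.
\end{lemma}

\begin{proof}
The action of $\Gamma$ on $\Gamma^S$ is free. So $\cB_S$ is equivalent to a sum of copies of $A$, one for each orbit, and $\bK(\cB_S)\simeq\bKH(\cB_S)$.

Put $\cN(w,w')=\cD_S(w,w')$ if $w$ and $w'$ lie in different orbits, and $\cN(w,w')=0$ otherwise. To see that $\cN$ is an ideal, it suffices to consider morphisms $r\colon w\to w'$ and $r'\colon w'\to w''$ of $\cC_S$, where $w=w''g$ and $w'$ lies in another orbit. The elements $(w'_s)^{-1}w_s$ are not all equal, so $w'_sv(r)>w_s$ for some $s$. Then $w''_sv(r'r)>w_s=w''_sg$. Hence $v(r'r)>g=d(w,w'')$, and $r'r$ vanishes in $\cD_S$, as required.

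On any set of $m$ objects we have $\cN^m=0$, since a path of length $m$ repeats an object and $\cN(w,w)=0$. Passing to the colimit over finite sets of objects, we get $\bKH(\cD_S)\simeq\bKH(\cD_S/\cN)$. The composite $\cB_S\to\cD_S\to\cD_S/\cN$ is an isomorphism of categories, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Consider the maps
$$\bK(A)_{h\Gamma}\simeq|\bK(\cB_{[\bullet]})|\longrightarrow|\bK(\cC_{[\bullet]})|\longrightarrow|\bKH(\cD_{[\bullet]})|.$$
Their composite is an equivalence by Lemma \ref{nil}, so the first map has a left homotopy inverse. By Proposition \ref{descent}, the augmentation identifies the middle term with $\bK(R)$. The inclusions $\cB_S\subseteq\cC_S$ are compatible with the augmentations, and for $S=\emptyset$ the inclusion is $A*\Gamma\subseteq R$. Hence the first map is the assembly map followed by $\bK(A*\Gamma)\to\bK(R)$. For the trivial action we have $\bK(A)_{h\Gamma}\simeq B\Gamma_+\wedge\bK(A)$, which gives the last assertion.
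\end{proof}

\end{document}
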